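\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mP}{\mathbb{P}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mK}{\mathcal{K}}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}

\title[Affine space and the structure of log smooth pairs]
{A characterization of affine space\\ and the structure of log smooth pairs\\ beyond the Bogomolov-Gieseker equality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a smooth affine variety is an affine space if it is swept out by the polynomial curves of least degree through one of its points, and that a normal affine variety with this property is a cone. This yields a logarithmic version of the theorem of Cho, Miyaoka and Shepherd-Barron for pairs with affine interior. We also describe log smooth pairs with almost nef logarithmic tangent bundle: after an \'etale cover and blow-ups of strata, their slope rationally connected quotient is a log smooth morphism onto a toric fiber bundle over an Abelian variety.
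\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $(X,D)$ be a log smooth pair of dimension $n$ and $H$ be an ample divisor. Suppose that $T_X(-\log D)$ is $H$-semistable and attains the Bogomolov-Gieseker bound:
\begin{equation}\label{BG}
\left(c_2\bigl(T_X(-\log D)\bigr)-\frac{n-1}{2n}\,c_1\bigl(T_X(-\log D)\bigr)^2\right)H^{n-2}=0 .
\end{equation}
When $-(K_X+D)$ is nef, Iwai found two kinds of such pairs.

\begin{thm}\cite[Theorem 1.5]{Iwa21}\label{iwai}
In this situation, with $n\ge2$, either $(X,D)$ is a toric fiber bundle over a finite \'etale quotient of an Abelian variety, or $X$ is rationally connected, $K_X+D\not\equiv0$ and $T_X(-\log D)\cong L^{\oplus n}$ for a line bundle $L$. A pair of the second kind that is a Mori fiber space is $(\mP^n,H_{\mP^n})$, where $H_{\mP^n}$ is a hyperplane.
\end{thm}

Druel \cite{Dru21} completed this classification and removed the nefness assumption. Both works require $T_X(-\log D)$ to be projectively flat. When $D=0$, much less is needed to recognize $\mP^n$.

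\begin{thm}\cite{CMSB02}, \cite{Keb02}\label{cmsb}
A smooth projective uniruled variety $X$ of dimension $n$ is isomorphic to $\mP^n$ if $-K_X\cdot C\ge n+1$ for every rational curve $C$ through a general point.
\end{thm}

In this paper we treat both alternatives of Theorem \ref{iwai} with no semistability and no condition on $c_2$. For the second one, rational curves are replaced by affine lines.

\begin{defn}
An \emph{$\A^1$-curve} on a variety $U$ is a nonconstant morphism $\gamma:\A^1\to U$. It is a curve \emph{through $x$} if $\gamma(0)=x$. If $U\subset\A^N$, the \emph{degree} of $\gamma$ is the largest degree of its $N$ coordinate polynomials. If $U=X\setminus D$ for a log smooth pair $(X,D)$, we extend $\gamma$ to $\mP^1\to X$ and set
$$\delta(\gamma):=\deg\gamma^*T_X(-\log D)=-\deg\gamma^*(K_X+D).$$
\end{defn}

Our main theorem concerns arbitrary affine varieties.

\begin{thm}\label{cone}
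Let $U\subset\A^N$ be a normal closed subvariety of dimension $n\ge1$, and let $X$ be the normalization of its closure in $\mP^N$. Let $x\in U$ lie on an $\A^1$-curve. Assume that the $\A^1$-curves of least degree through $x$ sweep out a dense subset of $U$.
\begin{enumerate}
\item $U$ is a cone. More precisely, $R:=\mO(U)$ has a grading $R=\bigoplus_{k\ge0}R_k$ with $R_0=\C$ such that $X\cong\Proj R[t]$ and $X\setminus U=\{t=0\}$, where $\deg t=1$.
\item If $U$ is smooth, then $U\cong\A^n$ and $(X,X\setminus U)\cong(\mP^n,H_{\mP^n})$.
\end{enumerate}
\end{thm}

Thus \emph{a smooth affine variety is an affine space if and only if, for some closed embedding, it is swept out by the $\A^1$-curves of least degree through some point}. The point need not be general. Nothing is assumed about the topology of $U$ or about the singularities of $X$ at infinity.

For log smooth pairs the hypothesis can be made numerical, and we obtain the logarithmic counterpart of Theorem \ref{cmsb}.

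\begin{thm}\label{length}
Let $(X,D)$ be a log smooth pair of dimension $n\ge1$ such that $U:=X\setminus D$ is affine. Let $x\in U$ lie on an $\A^1$-curve. If $\delta(\gamma)\ge n$ for every $\A^1$-curve $\gamma$ through $x$, then $(X,D)\cong(\mP^n,H_{\mP^n})$.
\end{thm}

Chen and Tseng \cite{CT26} recently proved the conjecture of Keel and M\textsuperscript{c}Kernan on the existence of $\A^1$-curves. Combining their result with Theorem \ref{length} gives the optimal bound for $\delta$.

\begin{cor}\label{bound}
Let $(X,D)$ be a log smooth pair of dimension $n\ge2$ such that $X\setminus D$ is affine and $K_X+D$ is not pseudo-effective. Unless $(X,D)\cong(\mP^n,H_{\mP^n})$, a very general point lies on an $\A^1$-curve $\gamma$ with
$$1\le\delta(\gamma)\le n-1 .$$
In particular, $(X,D)\cong(\mP^n,H_{\mP^n})$ if $K_X+D\equiv rL$ for a Cartier divisor $L$ and an integer $r\ge n$.
\end{cor}

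For a semistable bundle satisfying (\ref{BG}), the pull-back to $\mP^1$ is of the form $\mO(a)^{\oplus n}$, so $n$ divides every $\delta(\gamma)$. Corollary \ref{bound} shows that, for pairs with affine interior, this divisibility alone forces the last conclusion of Theorem \ref{iwai}.

We turn to the first alternative. The paper \cite{Iwa21} was motivated by the question of Campana, Cao and Matsumura \cite{CCM21} on the regularity of Campana's slope rationally connected (sRC) quotient. Iwai showed that this quotient need not be a morphism even if $T_X(-\log D)$ is nef \cite[Conjecture 4.6 and Proposition 4.7]{Iwa21}. We show that, up to an \'etale cover, blowing up strata of $D$ always repairs this. It suffices that $T_X(-\log D)$ be almost nef (Definition \ref{def}), which is weaker than nef and than pseudo-effective in the sense of \cite{HIM22}.

\begin{thm}\label{structure}
Let $(X,D)$ be a log smooth pair with $T_X(-\log D)$ almost nef. Then there are a pair $(X',D')$, obtained from $(X,D)$ by a finite \'etale cover followed by blow-ups of strata, and a surjective morphism $f:X'\to Y$ with connected fibers, with the following properties.
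\begin{enumerate}
\item $Y$ is a toric fiber bundle over an Abelian variety. We denote its toric boundary by $B$, so that $K_Y+B\sim0$.
\item $f$ is log smooth: $f^{-1}(B)\subset D'$, and $T_{X'}(-\log D')\to f^*T_Y(-\log B)$ is surjective.
\item A very general fiber $G$ is rationally connected, and $(G,D'|_G)$ is slope rationally connected with almost nef logarithmic tangent bundle.
\end{enumerate}
In particular, $f$ is an sRC-quotient.
\end{thm}

Section \ref{examples} shows that the bound $n$ and the affineness of $U$ are both needed in Theorem \ref{length}. It also shows that nefness of $-(K_X+D)$ cannot replace the hypothesis of Theorem \ref{structure}.

We indicate the closest earlier work. Chen and Zhu \cite[Theorem 1.10]{CZ} used $\A^1$-curves to show that $(\mP^n,0)$ and $(\mP^n,H_{\mP^n})$ are the only log smooth pairs with ample logarithmic tangent bundle. Characterizations by the index, under a Fano or extremal ray hypothesis, are due to Fujita \cite{Fuj14} and to Fujino and Miyamoto \cite{FM21}. The idea of recognizing $\mP^n$, or a cone, from a single vector field goes back to Mori and Sumihiro \cite{MS78} and Wahl \cite{Wah83}. In Theorem \ref{cone} we construct such a vector field as the trace of the Euler field on the space of curves through $x$. The proof does not use Theorem \ref{cmsb}.

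Theorem \ref{structure} is known for $D=0$ by \cite{HIM22} and \cite{Iwa22}, and for numerically flat $T_X(-\log D)$ by Druel and Lo Bianco \cite{DLB22}. For nef $T_X(-\log D)$, the smooth fibration onto an \'etale quotient of an Abelian variety appears in \cite{Iwa21} and \cite[Section 3]{Dru21}. We start from their argument.

\begin{rem}
Two things are not achieved here. We do not classify the pairs with non-affine interior that satisfy the numerical condition of Theorem \ref{length}; some are given in Subsection \ref{hirz}. Nor do we classify the fibers in Theorem \ref{structure}.
\end{rem}

\section{Preliminaries}

All varieties are irreducible and defined over $\C$. A \emph{log smooth pair} is a smooth projective variety $X$ with a reduced simple normal crossing divisor $D=\sum_{i=1}^lD_i$. A \emph{stratum} is a component of an intersection of some of the $D_i$. After an \'etale cover or the blow-up of a stratum, we replace $D$ by its reduced inverse image. The logarithmic tangent bundle is then replaced by its pull-back.

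\begin{defn}\label{def}
\
\begin{enumerate}
\item A vector bundle $E$ on $X$ is \emph{almost nef} if there is a countable union $Z$ of proper subvarieties such that $E$ is nef on every curve not contained in $Z$.
\item \cite{Cam16} A log smooth pair $(X,D)$ is \emph{slope rationally connected} if, for every ample line bundle $L$, we have $H^0(X,\Omega^1_X(\log D)^{\otimes m}\otimes L)=0$ for $m\gg0$.
\end{enumerate}
\end{defn}

Condition (2) holds if the minimal slope $\mu_{H,\min}(T_X(-\log D))$ is positive for some ample $H$. We shall use the following known results.

\begin{thm}\label{known}
Let $X$ be a smooth projective variety and $H$ be an ample divisor.
\begin{enumerate}
\item \cite[Theorem 1.8]{HP19} An almost nef vector bundle on $X$ with $c_1\equiv0$ is numerically flat.
\item \cite{Iwa22} If $T_X$ is almost nef, then $X$ has a smooth morphism with rationally connected fibers onto a finite \'etale quotient of an Abelian variety.
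\item \cite[Theorem 1.1]{CP19} A foliation $\mathcal F\subset T_X$ with $\mu_{H,\min}(\mathcal F)>0$ has algebraic leaves, and the closure of a general leaf is rationally connected.
\item \cite[Theorem 1.1]{CT26} Let $(X,D)$ be log smooth and $C\not\subset D$ be a curve with $(K_X+D)\cdot C<0$. Then a general point of $C$ lies on an $\A^1$-curve of $X\setminus D$.
\end{enumerate}
\end{thm}

Part (4) is used only for Corollary \ref{bound}.

Almost nefness passes to exterior powers, to pull-backs by surjective morphisms, to restrictions to subvarieties not contained in $Z$, and to the target of a generically surjective map of bundles. An almost nef line bundle is pseudo-effective \cite{BDPP13}. Hence every torsion-free quotient of an almost nef bundle has pseudo-effective determinant. The next lemma is standard.

\begin{lem}\label{flat}
Let $E$ be an almost nef vector bundle on a smooth projective variety $X$ of dimension $n$.
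\begin{enumerate}
\item A nonzero map from $E$ to a numerically trivial line bundle is surjective.
\item A torsion-free quotient $Q$ of $E$ with $c_1(Q)H^{n-1}\le0$ is a numerically flat vector bundle, and $\ker(E\to Q)$ is almost nef.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose that the map vanishes at $p$. Join $p$ by an irreducible curve to a point outside $Z$ where it does not vanish. On the normalization of this curve, $E$ has a quotient of negative degree, which is absurd.

(2) Let $q$ be the rank of $Q$. Since $\det Q$ is pseudo-effective, it is numerically trivial. By (1), $\wedge^qE\to\det Q$ is surjective. Through the Pl\"ucker embedding it defines a quotient bundle of $E$. This bundle agrees with $Q$ generically, hence everywhere. Now Theorem \ref{known} (1) applies to $Q$. The kernel is a quotient of $\wedge^{q+1}E\otimes(\det Q)^{-1}$, so it is almost nef.
\end{proof}

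The following estimate is due to Keel and M\textsuperscript{c}Kernan \cite[Section 5]{KM99}. We include a proof based on an auxiliary family from \cite{CT26}.

\begin{lem}\label{deform}
Let $(X,D)$ be log smooth and $\gamma$ be an $\A^1$-curve on $X\setminus D$ through $x$. Write $\gamma^*D_i=c_i\cdot\infty$. Then $\gamma$ belongs to an irreducible family, of dimension at least $\delta(\gamma)$, of distinct maps $\gamma':\mP^1\to X$ with $\gamma'(0)=x$ and $\gamma'^*D_i=c_i\cdot\infty$ for all $i$.
\end{lem}

\begin{proof}
Let $\sigma_i$ and $\tau_i$ be the canonical sections of $\mO_X(D_i)$ and $\mO_{\mP^1}(c_i\cdot\infty)$. Over $X\times\mP^1$, consider the $(\C^*)^l$-torsor of isomorphisms $u_i:\mO_X(D_i)\to\mO_{\mP^1}(c_i\cdot\infty)$. Let $W$ be the subscheme given by $u_i(\sigma_i)=\tau_i$ for all $i$.

At a point of $D_i$, the $i$-th equation can be solved for a local coordinate defining $D_i$. Elsewhere it can be solved for $u_i$. So $W\to\mP^1$ is smooth of relative dimension $n$. Its sections correspond to the maps $\gamma'$ with $\gamma'^*D_i=c_i\cdot\infty$. Along the section given by $\gamma$, the relative tangent bundle $\mathcal N$ has degree $-\deg\gamma^*K_X-\sum c_i=\delta(\gamma)$. By \cite[Theorem II.1.7]{Kol96}, the sections with the same value at $0$ form a scheme of dimension at least $\chi(\mathcal N(-1))=\delta(\gamma)$ at this section.
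\end{proof}

\section{Proofs}

\begin{proof}[Proof of Theorem \ref{cone}]
We may assume that $x$ is the origin. Let $z_1,\dots,z_N$ be the coordinates of $\A^N$, and let $d$ be the least degree of an $\A^1$-curve through $x$. The polynomial maps
$$\gamma(s)=a_1s+\dots+a_ds^d\qquad(a_k\in\C^N)$$
with image in $U$ form a closed subset $\mathcal M\subset(\C^N)^d$. Rescaling $s$ defines a $\C^*$-action on $\mathcal M$ for which $a_k$ has weight $k$. By the minimality of $d$,
\begin{equation}\label{leading}
a_d\ne0\quad\text{on }\mathcal M\setminus\{0\}.
\end{equation}

The image of the evaluation map $\gamma\mapsto\gamma(1)$ is the union of the curves in $\mathcal M$. So some irreducible component of $\mathcal M$ dominates $U$. Let $M$ be its normalization. The $\C^*$-action lifts to $M$, and $S:=\mO(M)=\bigoplus_{k\ge0}S_k$ is a normal graded domain with $S_0=\C$. The only point of $M$ over $0\in\mathcal M$ is the vertex.

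Evaluation embeds $R$ in $S$ by $z_j\mapsto a_{1,j}+\dots+a_{d,j}$. The subring $R$ need not be graded. For $0\ne g\in S$, let $\deg g$ be the degree of its highest homogeneous part, and put $\deg 0=-\infty$. The spaces
$$R_{\le k}:=\{h\in R\mid\deg h\le k\}$$
are finite-dimensional and exhaust $R$.

\begin{claim}\label{trace}
$S$ is finite over $R$, and the normalized trace
$$\rho:=\frac{1}{[\C(M):\C(U)]}\Tr_{\C(M)/\C(U)}:S\longrightarrow R$$
satisfies $\deg\rho(g)\le\deg g$ for all $g\in S$. Moreover, $H^0(X,\mO_X(kA))=R_{\le kd}$ for $k\ge0$, where $A$ is the pull-back to $X$ of the hyperplane at infinity.
\end{claim}

\begin{proof}[Proof of Claim \ref{trace}]
Set $\overline M:=\Proj S[t]$ with $\deg t=1$. This is a normal projective variety, and $E:=\overline M\setminus M=\Proj S$ is a prime divisor. An element $g=g_0+\dots+g_k\in S$ with $g_k\ne0$ defines the rational function
$$(g_k+tg_{k-1}+\dots+t^kg_0)/t^k$$
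on $\overline M$. Hence $\deg$ is a positive multiple of $-\ord_E$.

By (\ref{leading}), the forms of degree $d$
$$t^d,\qquad a_{d,j}+t\,a_{d-1,j}+\dots+t^{d-1}a_{1,j}\quad(1\le j\le N)$$
have no common zero on $\overline M$. They define a finite morphism $\overline M\to\mP^N$ which extends the evaluation map. It factors through a finite surjective morphism $\pi:\overline M\to X$, and $\pi^{-1}(X\setminus U)=E$.

It follows that $S$ is finite over $R$, and $\rho(S)\subset R$ because $R$ is normal. It also follows that $X\setminus U$ is a prime divisor $E_0$ and that $E$ is the only prime divisor over it. So $\ord_{E_0}$ has a unique extension $v$ to $\C(M)$, and $v$ is a positive multiple of $\ord_E$.

Extend $v$ to a Galois closure of $\C(M)/\C(U)$. By uniqueness, all conjugates of $g\in\C(M)$ have valuation $v(g)$. Hence $v(\Tr g)\ge v(g)$, which is the required inequality.

Finally, the coefficient of $E_0$ in $A$ is $\max_j(-\ord_{E_0}z_j)$, and $\max_j\deg z_j=d$. This gives the last assertion.
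\end{proof}

Let $\theta$ be the Euler derivation of $S$, which acts on $S_k$ as multiplication by $k$. Define
$$\xi:R\to R,\qquad\xi(h):=\rho(\theta h).$$
Since $\rho$ is $R$-linear, $\xi$ is a derivation. If $h\in R_{\le k}$, then $\deg(\theta h-kh)\le k-1$. As $\rho$ is the identity on $R$, Claim \ref{trace} gives
$$\xi(h)-kh=\rho(\theta h-kh)\in R_{\le k-1}.$$
Therefore $\xi(\xi-1)\cdots(\xi-k)$ vanishes on $R_{\le k}$. So $\xi$ is diagonalizable with eigenvalues in $\Z_{\ge0}$, and every nonzero element of $R_k:=\ker(\xi-k)$ has degree exactly $k$. We obtain
$$R=\bigoplus_{k\ge0}R_k,\qquad R_{\le k}=R_0\oplus\dots\oplus R_k,\qquad R_0=\C .$$
By the Leibniz rule this is a grading of the ring $R$. By Claim \ref{trace}, the section ring of the ample divisor $A$ is the $d$-th Veronese subring of $R[t]$, and the canonical section of $A$ is $t^d$. This proves (1).

Assume now that $U$ is smooth. Let $\mathfrak m:=\bigoplus_{k>0}R_k$, and choose homogeneous elements $y_1,\dots,y_n$ whose classes form a basis of $\mathfrak m/\mathfrak m^2$. They generate $R$. Since $\dim R=n$, we have $R=\C[y_1,\dots,y_n]$ with the $y_i$ algebraically independent.

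Let $w_i\ge1$ be the weight of $y_i$. Each $z_j$ lies in $R_{\le d}$, so its degree in the variable $y_i$ is at most $d/w_i$. Hence the line through $x$ parallel to the $y_i$-axis is an $\A^1$-curve of degree at most $d/w_i$ in $\A^N$. The minimality of $d$ forces $w_i=1$ for all $i$. Thus $X\cong\Proj\C[y_1,\dots,y_n,t]=\mP^n$, and $\{t=0\}$ is a hyperplane.
\end{proof}

\begin{proof}[Proof of Theorem \ref{length}]
We first control degenerations of $\A^1$-curves. This is where the affineness of $U$ is essential.

\begin{claim}\label{limit}
Let $(T,o)$ be a smooth pointed curve, and let $\gamma_t$, $t\in T\setminus\{o\}$, be an algebraic family of maps $\mP^1\to X$ with $\gamma_t(0)=x$ and $\gamma_t^{-1}(D)=\{\infty\}$. Then some component of the limit cycle at $o$ is the closure of an $\A^1$-curve through $x$.
\end{claim}

\begin{proof}[Proof of Claim \ref{limit}]
Blow up points of $\mP^1\times T$ over $o$ to obtain a smooth surface $\Sigma$ and a morphism $g:\Sigma\to X$. The fiber $\Sigma_o$ is a tree of smooth rational curves. The strict transform $\Gamma$ of $\{\infty\}\times T$ meets it in one point. The divisor $g^{-1}(D)$ is the union of $\Gamma$ and some components of $\Sigma_o$.

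We show that $g^{-1}(D)$ is connected. Otherwise it has a connected component $Z'$ disjoint from $\Gamma$. Then $Z'$ is a proper part of $\Sigma_o$, so its intersection form is negative definite. For $0\ne h\in\mO(U)$ with $g^*h\ne0$, let $P$ be the part of the polar divisor of $g^*h$ supported on $Z'$. The remaining poles are disjoint from $Z'$, so
$$0=\operatorname{div}(g^*h)\cdot P\ge-P^2 .$$
Hence $P=0$. Thus every function on $U$ pulls back to a function regular near $Z'$. Since $U$ is affine, $g(Z')\subset U$, a contradiction.

Consequently $Z:=g^{-1}(D)\cap\Sigma_o$ is connected. The set $g(\Sigma_o)$ is a connected curve containing $x$. So there is a component $C$ of $\Sigma_o$, not contracted by $g$, with $x\in g(C)$. Then $C\not\subset Z$, and since $\Sigma_o$ is a tree, $C$ meets $Z$ in at most one point. It does meet $Z$, because $U$ contains no complete curve. So $C\setminus Z\cong\A^1$, and the claim follows.
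\end{proof}

Fix an ample divisor $H$. Let $e$ be the least $H$-degree of an $\A^1$-curve through $x$, and let $\gamma$ attain it. The normalization of the image of an $\A^1$-curve in $U$ is again $\A^1$. So every $\A^1$-curve through $x$ of $H$-degree $e$ is birational onto its image.

By Lemma \ref{deform}, $\gamma$ lies in an irreducible family $V$ of such curves with $\dim V\ge n$. Two members with the same image differ by an automorphism $s\mapsto as+b$, and there are finitely many choices for $b$. Hence the closure $\mathcal C$ of the image of $V$ in the Chow variety of $X$ has dimension at least $n-1$.

By Claim \ref{limit} and the minimality of $e$, every cycle in $\mathcal C$ is a reduced and irreducible rational curve through $x$. By bend-and-break \cite[Section II.5]{Kol96}, only finitely many members of $\mathcal C$ pass through a given point $y\ne x$. So the members of $\mathcal C$ cover $X$. A projective variety covered by a proper family of irreducible rational curves through one point has Picard number one \cite[Corollary II.4.21]{Kol96}.

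Hence $D$ is ample. Embed $X$ in $\mP^N$ by a very ample multiple $mD$, so that $U=X\cap\A^N$. The degree of an $\A^1$-curve in $\A^N$ is its intersection number with $mD$, which is a fixed multiple of its $H$-degree. So the members of $V$ have least degree among the $\A^1$-curves through $x$, and they sweep out a dense subset of $U$. Theorem \ref{cone} (2) gives $(X,D)\cong(\mP^n,H_{\mP^n})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{bound}]
The $\A^1$-curves on $U=X\setminus D$ fall into countably many irreducible families $V$ with constant contact orders at $\infty$. Let $Z$ be the union of the closures of the images of those maps $V\times\A^1\to U$ which are not dominant.

Let $\gamma$ be a general member of a dominant family $V$. As the contact orders are constant, tangent vectors to $V$ give sections of $\gamma^*T_X(-\log D)$. Together with $\partial/\partial s$, they generate this bundle generically. Hence it is a sum of line bundles of nonnegative degree. It receives a nonzero map from $T_{\mP^1}(-\log\infty)=\mO_{\mP^1}(1)$, so $\delta(\gamma)\ge1$. Since $\delta$ is constant on $V$, every $\A^1$-curve through a point outside $Z$ has $\delta\ge1$.

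By \cite{BDPP13} there is a curve $C\not\subset D\cup Z$ with $(K_X+D)\cdot C<0$. By Theorem \ref{known} (4), some point of $C\setminus Z$ lies on an $\A^1$-curve. So a dominant family exists, and a general point of $U$ lies on an $\A^1$-curve. Now apply Theorem \ref{length} at such a point outside $Z$. For the last assertion, note that $r$ divides every $\delta(\gamma)$.
\end{proof}

For Theorem \ref{structure} we first treat rationally connected varieties.

\begin{lem}\label{rc}
Let $(F,D_F)$ be a log smooth pair with $F$ rationally connected and $T_F(-\log D_F)$ almost nef. Set $V:=H^0(F,\Omega^1_F(\log D_F))$. Then the natural map $T_F(-\log D_F)\to V^*\otimes\mO_F$ is surjective. Its kernel $\mK$ is almost nef, and if $\mK\ne0$, then $\mu_{H,\min}(\mK)>0$ for every ample $H$.
\end{lem}

\begin{proof}
By Lemma \ref{flat} (1), no nonzero element of $V$ has a zero. This gives the surjectivity, and $\mK$ is almost nef by Lemma \ref{flat} (2).

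Suppose that $\mK/\mK'$ is a nonzero torsion-free quotient of nonpositive degree. By Lemma \ref{flat} (2), $Q:=T_F(-\log D_F)/\mK'$ is numerically flat. It is therefore trivial, because $F$ is simply connected and $H^1(F,\mO_F)=0$. Thus $\dim V\ge\operatorname{rank}Q>\dim V$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
The bundle $T_X$ is almost nef. By Theorem \ref{known} (2), after an \'etale cover there is a smooth morphism $a:X\to A$ with rationally connected fibers onto an Abelian variety. By Lemma \ref{flat}, the map $T_X(-\log D)\to a^*T_A$ is surjective with almost nef kernel. So every stratum of $D$ is smooth over $A$, and a very general fiber $(F,D_F)$ satisfies the hypotheses of Lemma \ref{rc}.

The finite parts of the Stein factorizations of the maps $D_i\to A$ are \'etale. After base change by an isogeny, we may assume that each $D_i$ meets each fiber of $a$ in a prime divisor.

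\emph{Construction of $f$.} For $\lambda\in\Z^l$, put $D_\lambda:=\sum\lambda_iD_i$, and let
$$\Lambda:=\{\lambda\in\Z^l\mid D_\lambda|_F\sim0\}.$$
This group does not depend on the fiber $F$, since $\operatorname{Pic}F$ injects into $H^2(F,\Z)$. Choose a basis $\lambda^1,\dots,\lambda^k$ of $\Lambda$. Then $\mO_X(D_{\lambda^j})\cong a^*L_j$ for line bundles $L_j$ on $A$. Let $s_j$ be the rational section of $a^*L_j$ with divisor $D_{\lambda^j}$. By the residue sequence, the forms $d\log(s_j|_F)$ are a basis of $H^0(F,\Omega^1_F(\log D_F))$.

Let $Y$ be the fiber product over $A$ of the $\mP^1$-bundles compactifying the $L_j$. Let $B$ be the union of the inverse images of their sections at $0$ and $\infty$. Then (1) holds. The sections $s_j$ define a morphism $X\setminus D\to Y\setminus B$.

By principalization of monomial ideals \cite{Gow05}, there is a sequence of blow-ups of strata $X'\to X$ after which the zeros and poles of each $s_j$ are disjoint. The morphism then extends to $f:X'\to Y$, and $f^{-1}(B)\subset D'$.

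By Lemma \ref{rc}, the forms $d\log s_j$ are pointwise independent on a very general fiber of $a$. So $f$ is surjective. It induces a nonzero map
$$\wedge^{\dim Y}T_{X'}(-\log D')\longrightarrow f^*\det T_Y(-\log B)\cong\mO_{X'},$$
which is surjective by Lemma \ref{flat} (1). This proves (2). In particular, over $Y\setminus B$, both $X'$ and all strata of $D'$ are smooth over the base.

\emph{Connectedness of the fibers.} The Stein factorization of $f$ gives a finite \'etale cover of $Y\setminus B$. Restrict it to a fiber $T\cong\operatorname{Hom}(\Lambda,\C^*)$ of $Y\setminus B\to A$. The restricted cover is connected, since the corresponding fiber $F$ of $a$ is irreducible.

Suppose that it is nontrivial. Then there are a prime $p$ and $\lambda\in\Lambda\setminus p\Lambda$ such that the character $\lambda$ has a $p$-th root in $\C(F)$. The divisor of this root is $\frac1pD_\lambda|_F$. So $\lambda/p\in\Lambda$, a contradiction. Hence $f$ has connected fibers.

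\emph{Proof of \textup{(3)}.} We may assume that the fibers of $f$ have positive dimension. From now on, $(F,D_F)$ denotes a very general fiber of $X'\to A$, and $T\subset Y$ denotes the torus over the same point. Blowing up strata does not change the space of logarithmic $1$-forms. So the bundle $\mK$ of Lemma \ref{rc} is the relative logarithmic tangent bundle of $f|_F$.

The foliation defined by $f|_F$ contains $\mK$ as a subsheaf of full rank, and hence has positive minimal slope. By Theorem \ref{known} (3), a general fiber over $T$ is rationally connected. By smoothness, so is every fiber $G$ over $T$. Put $D_G:=D'|_G$.

\begin{claim}\label{noforms}
$H^0(G,\Omega^1_G(\log D_G))=0$.
\end{claim}

\begin{proof}[Proof of Claim \ref{noforms}]
Otherwise, by the residue sequence, a nonzero divisor supported on $D_G$ is principal. Base change the family $f^{-1}(T)\to T$ by an isogeny $T'\to T$ such that all boundary components have connected fibers. Our divisor then extends to a boundary divisor which is linearly trivial on every fiber. Since $\operatorname{Pic}T'=0$, it is principal. We get a unit $u$ on the finite \'etale cover $(F\setminus D_F)\times_TT'$ of $F\setminus D_F$ which is nonconstant on the fibers over $T'$.

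Let $\nu:\widetilde F\to F$ be the normalization of $F$ in this cover. It is branched only along $D_F$. So $d\log u$ is a section of $\nu^*\Omega^1_F(\log D_F)$ in codimension one, and hence everywhere. Its image in $\nu^*\mK^*$ is nonzero. But $\mK^*$ has negative maximal slope, and so does its pull-back by the finite morphism $\nu$. This is a contradiction.
\end{proof}

For very general $G$, the bundle $T_G(-\log D_G)=\mK|_G$ is almost nef. By Claim \ref{noforms} and Lemma \ref{rc} applied to $(G,D_G)$, it has positive minimal slope. Hence $(G,D_G)$ is slope rationally connected.
\end{proof}

\section{Examples}\label{examples}

\subsection{Cones and quadrics}
Let $U$ be the affine cone over a projectively normal variety, and let $x$ be its vertex. The lines through $x$ cover $U$. So smoothness cannot be omitted in Theorem \ref{cone} (2).

Let $X\subset\mP^{n+1}$ be a smooth quadric with $n\ge2$, and let $D$ be a smooth hyperplane section. Then $X\setminus D$ is affine and $-(K_X+D)\sim(n-1)D$. Every $\A^1$-curve has $\delta\ge n-1$, with equality for lines. So the bounds in Theorem \ref{length} and Corollary \ref{bound} are optimal.

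\subsection{Hirzebruch surfaces}\label{hirz}
Consider Iwai's pairs $(\mathbb F_m,C_0+C_\infty)$ with $m\ge1$, where $C_0$ and $C_\infty$ are disjoint sections \cite[Subsection 4.2]{Iwa21}. The interior is the quotient of $\C^2\setminus\{0\}$ by the $m$-th roots of unity. The images of affine lines avoiding the origin give $\A^1$-curves through every point.

The ruling cuts out copies of $\C^*$ on the interior, so no $\A^1$-curve lies in a fiber. The class $-(K_{\mathbb F_m}+C_0+C_\infty)$ is twice the class of a fiber. Hence $\delta(\gamma)\ge2$ for every $\A^1$-curve $\gamma$. So Theorem \ref{length} fails if $U$ is not assumed to be affine.

\subsection{On the positivity assumption in Theorem \ref{structure}}
Let $E$ be an elliptic curve. Let $X$ be the blow-up of $E\times\mP^1$ at a point of $E\times\{\infty\}$, and let $D$ be the strict transform of this section. Then $-(K_X+D)$ is the pull-back of $\mO_{\mP^1}(1)$, hence nef.

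The ruling $X\to E$ has general fiber $(\mP^1,\infty)$ and is an sRC-quotient. One of its fibers has a node outside $D$, and neither \'etale covers nor blow-ups of strata remove this node. So Theorem \ref{structure} does not extend to pairs with $-(K_X+D)$ nef, in line with the failure for log canonical pairs noted in \cite{CCM21}.

\end{document}
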